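\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Intertwiners of analytic Toeplitz operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 47B35; 47B33, 30J05}

\begin{abstract}
Let $f$ and $g$ be nonconstant bounded analytic functions on the open unit disk $\D$, and let $T_f$ and $T_g$ be the corresponding multiplication operators on the Hardy space $H^2$. We prove that $XT_f=T_gX$ has a nonzero bounded solution exactly when $g\circ u=f\circ\phi$ for some inner function $u$ and some analytic selfmap $\phi$ of $\D$. As applications, we show that $T_f$ is reducible exactly when $f$ is a function of an inner function of degree greater than one or is invariant under a nontrivial automorphism of $\D$, and that for every nonconstant $f$ in the disk algebra, $T_f$ has the same commutant as multiplication by a finite Blaschke product.
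\end{abstract}

\maketitle

\section{Introduction}

This paper answers two old questions about the operators $T_f\colon h\mapsto fh$ on the Hardy space $H^2$, where $f\in H^\infty$. The first goes back to Deddens \cite{De} in 1971: for which $f$ and $g$ is there a nonzero bounded operator $X$ with $XT_f=T_gX$? The second goes back to Nordgren \cite{N1} in 1967: for which $f$ does $T_f$ have a nontrivial reducing subspace? The answers we know of in the literature restrict the valence of the symbol or require it to be of a special kind, such as an inner function or a covering map. Ours apply to all nonconstant symbols.

The method comes from Bourdon's proof \cite{Bo} that an invertible weighted composition operator $h\mapsto\psi\cdot(h\circ\phi)$ has an automorphism as its symbol $\phi$. He continues $\phi^{-1}$ meromorphically by writing it as a quotient of two functions in the space. He then shows that this continuation is incompatible with $\phi$ having radial limits inside $\D$ on a set of positive measure, so that $\phi$ is inner. We apply this plan to the multivalued function $f^{-1}\circ g$. We write the kernel of an intertwiner as a quotient, whose poles lie on the curve $g(z)=f(w)$, and show that $z$ is an inner function on every branch of the curve that carries a pole. The Luzin--Privalov theorem takes the place of the local inversion used in \cite{Bo}.

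In what follows, $f$ and $g$ are nonconstant functions in $H^\infty$, operators are bounded, and selfmaps of $\D$ are analytic. Inner functions are nonconstant, and the \emph{degree} of an inner function $u$ is $\dim(H^2\ominus uH^2)$. We write $C_\phi h=h\circ\phi$, $m$ for normalized Lebesgue measure on $\partial\D$, $L^2=L^2(m)$, and $P[b]$ for the Poisson integral of $b$. Radial limits of $h$ are denoted by $h^*$, with the convention that $h^*=h$ on $\D$. The commutant of $T$ is $\{T\}'$. A \emph{pair for $(f,g)$} consists of an inner function $u$ and a selfmap $\phi$ such that
\begin{equation}\label{pair}
g\circ u=f\circ\phi .
\end{equation}
It is an \emph{inner pair} if $\phi$ is inner too. In the terminology of Stephenson \cite{S1}, a pair exists when $g$ is \emph{weakly subordinate} to $f$.

Deddens \cite{De} showed that a nonzero intertwiner can exist only if $g(\D)$ lies in the closure of $f(\D)$. Ordinary subordination, $g=f\circ\phi$, is sufficient, since $C_\phi$ is then an intertwiner. The closest work to ours is that of Bourdon and Shapiro \cite{BS}. Building on Cowen \cite{C1}, they studied the gap between these conditions and obtained subordination under valence hypotheses, for example when $f$ covers some open subset of $g(\D)$ exactly once. Theorem~\ref{main} below shows that the exact condition, in general, is weak subordination. Its sufficiency follows easily from the Wold decomposition; the new part is its necessity.

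Nordgren \cite{N1} asked whether the symbol of a reducible $T_f$ must be a function of an inner function of degree greater than one. Abrahamse \cite{Ab} showed that it need not, because automorphic symbols are a second source of reducing subspaces; see also \cite{AB}. Theorem~\ref{red} shows that there is no third source. Deddens and Wong \cite{DW} asked the related question whether $\{T_f\}'=\{T_u\}'$ for some inner $u$. This fails in general \cite{Ab,C2}. It holds for entire $f$ \cite{BDU} and, by work of Thomson \cite{Th} and Cowen \cite{C1}, whenever the inner factor of $f-f(a)$ is a finite Blaschke product for some $a\in\D$. Theorem~\ref{disk} proves it for the whole disk algebra, and for $H^\infty\cap\mathrm{VMOA}$, with no assumption on valence. These applications occupy Section 3. For the parallel problems on the Bergman space, see \cite{GH,GHLZ}.

\section{Intertwining of $T_f$ and $T_g$ for arbitrary bounded symbols}

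This section contains our main theorem and a companion for intertwiners that extend to $L^2$. For $z\in\D$, put
\[
\Sigma(z)=\{\phi(t): (u,\phi)\text{ is a pair for }(f,g),\ t\in\D,\ u(t)=z\},
\]
and define $\Sigma_0(z)$ in the same way using only inner pairs. These are subsets, possibly empty, of $f^{-1}(g(z))$. On $\D$, ``almost every'' refers to area measure.

\begin{theorem}\label{main}
Let $f,g\in H^\infty$ be nonconstant.
\begin{itemize}
\item[(a)] There is a nonzero operator $X$ on $H^2$ with $XT_f=T_gX$ if and only if $g\circ u=f\circ\phi$ for some inner function $u$ and some selfmap $\phi$ of $\D$.
\item[(b)] An operator $X$ on $H^2$ satisfies $XT_f=T_gX$ if and only if almost every $z\in\D$ has the following property: $(Xh)(z)=0$ for every $h\in H^2$ that vanishes on $\Sigma(z)$.
\end{itemize}
\end{theorem}

Neither of the two simpler candidates can replace the condition in (a). If $f(z)=z^2$ and $g(z)=z$, then $(z^2,z)$ is a pair, although $g$ is not subordinate to $f$. If instead $g(z)=z$ and $f$ is the square of a conformal map of $\D$ onto $\D\setminus[1/2,1)$, then $f(\D)=g(\D)$. There is no pair in this case, by (F3) below, because $f$ is not inner.

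We use the following facts, together with standard Hardy space theory \cite{Ga}.
\begin{itemize}
\item[(F1)] If $\phi$ is a nonconstant selfmap, then $C_\phi$ is bounded on $H^2$, the preimage under $\phi^*$ of a null subset of $\partial\D$ is null, and $(h\circ\phi)^*=h^*\circ\phi^*$ a.e.\ for each $h\in H^2$ (see \cite{Ry,CM}).
\item[(F2)] If $u$ is inner and $b\in L^\infty(m)$, then $P[b]\circ u=P[b\circ u^*]$ (see \cite{N2}).
\item[(F3)] A composite $\phi\circ\sigma$ of nonconstant selfmaps is inner if and only if $\phi$ and $\sigma$ are both inner. Indeed, (F1) gives sufficiency and shows that $\sigma$ is inner if $\phi\circ\sigma$ is. In that case $P[1-|\phi^*|]\circ\sigma=0$ by (F2), so $\phi$ is inner.
\item[(F4)] For all $\lambda\in\C$ outside a set of logarithmic capacity zero, and hence of area zero, $f-\lambda$ has no singular inner factor \cite{Ru}. For inner $u$ this is Frostman's theorem: $(u-a)/(1-\bar au)$ is a Blaschke product for all $a\in\D$ outside such a set. In particular, $\D\setminus u(\D)$ has capacity zero.
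\end{itemize}

We also need to parametrize the set
\[
V=\{(z,w)\in\D^2: g(z)=f(w)\},
\]
which is empty or an analytic curve. Its normalization is a proper analytic map with finite fibers from a possibly disconnected Riemann surface onto $V$, biholomorphic over the smooth points (see \cite{Ch}). Each component of this surface carries a nonconstant bounded analytic function, so its universal cover is $\D$. Composing a covering map with the normalization gives a map $(u,\phi)\colon\D\to V$, which we call a \emph{branch} of $V$. Here $u$ and $\phi$ are nonconstant selfmaps satisfying \eqref{pair}, but neither need be inner. Branches have three properties.
\begin{itemize}
\item[(B1)] Their images are the irreducible components of $V$, which form a locally finite cover of $V$ by closed sets.
\item[(B2)] Every nonconstant analytic map $\D\to V$ equals $(u\circ\sigma,\phi\circ\sigma)$ for some branch $(u,\phi)$ and selfmap $\sigma$. To find $\sigma$, lift the map to the normalization and then to the universal cover.
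\item[(B3)] For each branch, $\max(|u^*|,|\phi^*|)=1$ a.e.\ on $\partial\D$.
\end{itemize}
To check (B3), suppose that $(u,\phi)$ tends to a point of $\D^2$ along a radius. The normalization is proper with finite fibers, so the corresponding path in the Riemann surface converges. A lift of a convergent path under a covering map converges. Thus the radius converges to a point of $\D$, which is absurd.

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with sufficiency. Let $u$ be inner and let $(e_j)$ be an orthonormal basis of $H^2\ominus uH^2$. The functions $e_ju^n$, $n\ge0$, form an orthonormal basis of $H^2$. Hence the weighted composition operators $W_jh=e_j\cdot(h\circ u)$ are isometries whose ranges are mutually orthogonal and span $H^2$. Since $T_{k\circ u}W_j=W_jT_k$ for $k\in H^\infty$, we have
\begin{equation}\label{wold}
T_{k\circ u}=\sum_jW_jT_kW_j^*\qquad\text{and}\qquad W_j^*T_{k\circ u}=T_kW_j^*.
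\end{equation}
If $(u,\phi)$ is a pair and $X_j=W_j^*C_\phi$, then
\[
X_jT_f=W_j^*T_{f\circ\phi}C_\phi=W_j^*T_{g\circ u}C_\phi=T_gX_j .
\]
Some $X_j$ is nonzero because $C_\phi\neq0$. This proves sufficiency in (a). For sufficiency in (b), note that $(f-g(z))h$ vanishes on $\Sigma(z)$ for every $h\in H^2$. Thus $X(fh)(z)=g(z)(Xh)(z)$ for almost every $z$, and hence for every $z$.

Necessity in (a) follows from necessity in (b): if there is no pair, then every $\Sigma(z)$ is empty, and so $X=0$. It remains to assume that $XT_f=T_gX$ and to prove the property in (b).

\emph{Step 1: the kernel of $X$ is a quotient.} Consider the bilinear form
\[
[a,b]=\int_{\partial\D}a(\zeta)b(\zeta)\,\zeta\,dm(\zeta)
\]
on $L^2$. The annihilator of $H^2$ for this form is $H^2$ itself. If $c_w(\zeta)=1/(\zeta-w)$, then $[h,c_w]=h(w)$ for $h\in H^2$ and $w\in\D$. Put
\[
\kappa_n=\bar\zeta\,\overline{X^*(\zeta^n)},\qquad \ell_z=\sum_{n\ge0}z^n\kappa_n\quad(z\in\D).
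\]
Then $\|\kappa_n\|_2\le\|X\|$ and $(Xh)(z)=[h,\ell_z]$. For every $h\in H^2$,
\[
[h,(f-g(z))\ell_z]=X(fh)(z)-g(z)(Xh)(z)=0 .
\]
Therefore $(f-g(z))\ell_z$ is the boundary function of an element of $H^2$, which we denote by $N_X(z,\cdot)$. In other words, $\ell_z$ is the boundary function of the meromorphic function
\begin{equation}\label{quot}
w\mapsto\frac{N_X(z,w)}{f(w)-g(z)} .
\end{equation}
(For symbols of finite valence, the residues of \eqref{quot} are the coefficients in the local representations of Thomson and Cowen \cite{Th,C1}.)

The map $z\mapsto N_X(z,\cdot)$ is analytic with values in $H^2$. Hence
\[
N_X(z,w)=\sum_{n\ge0}z^nN_n(w),
\]
where $N_n\in H^2$, $\sum r^n\|N_n\|_2<\infty$ for all $r<1$, and
$N_n^*=f^*\kappa_n-\sum_{j=0}^n\hat g(j)\kappa_{n-j}$ a.e.
Also, for almost every $\zeta$ we have $\sum r^n|\kappa_n(\zeta)|<\infty$ for all $r<1$. Multiplying power series, we obtain a single null set $Z\subset\partial\D$ such that
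\begin{equation}\label{bdry}
\sum_{n\ge0}z^nN_n^*(\zeta)=\bigl(f^*(\zeta)-g(z)\bigr)\sum_{n\ge0}z^n\kappa_n(\zeta)
\end{equation}
for all $\zeta\in\partial\D\setminus Z$ and all $z\in\D$.

\emph{Step 2: if $(u,\phi)$ is a branch of $V$ and $u$ is not inner, then $N_X$ vanishes on its image.} Choose $r<1$ so that $E=\{\xi\in\partial\D:|u^*(\xi)|<r\}$ has positive measure. By (B3) and (F1), almost every $\xi\in E$ satisfies
\begin{equation}\label{onE}
\phi^*(\xi)\in\partial\D\setminus Z,\qquad f^*(\phi^*(\xi))=g(u^*(\xi)),
\end{equation}
and each $N_n\circ\phi$ has nontangential limit $N_n^*(\phi^*(\xi))$ at $\xi$. Consider the analytic function
\[
\Psi(t)=N_X(u(t),\phi(t))=\sum_{n\ge0}u(t)^nN_n(\phi(t)),\qquad t\in\D .
\]
Fix an aperture, and let $M_n$ be the corresponding nontangential maximal function of $N_n\circ\phi$. The maximal theorem and (F1) give $\|M_n\|_2\le C\|N_n\|_2$ with $C$ independent of $n$. Thus $\sum r^nM_n<\infty$ a.e. For almost every $\xi\in E$ we have $|u(t)|<r$ when $t$ is near $\xi$ in the approach region. By dominated convergence, the limit of $\Psi$ at $\xi$ through that region is
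\[
\sum_{n\ge0}u^*(\xi)^nN_n^*(\phi^*(\xi)),
\]
and this is $0$ by \eqref{bdry} and \eqref{onE}. Using countably many apertures, we see that $\Psi$ has nontangential limit $0$ almost everywhere on $E$. The Luzin--Privalov theorem says that an analytic function on $\D$ with nontangential limit $0$ on a set of positive measure vanishes identically. Thus $\Psi\equiv0$.

\emph{Step 3: removal of the poles.} By (F4), and because $f$ has only countably many critical values, almost every $\lambda\in\C$ is such that $f-\lambda$ has only simple zeros and no singular inner factor. Since $g$ is nonconstant, $g(z)$ is such a number for almost every $z$. Fix one of these $z$, and let $h\in H^2$ vanish on $\Sigma(z)$.

Let $w$ be a zero of $f-g(z)$, and choose a branch $(u,\phi)$ through $(z,w)$. If $u$ is inner, then $w\in\Sigma(z)$ and $h(w)=0$. If it is not, then $N_X(z,w)=0$ by Step 2. Hence the $H^1$ function $hN_X(z,\cdot)$ is divisible by the inner factor of $f-g(z)$. It follows that $hN_X(z,\cdot)/(f-g(z))$ belongs to the Smirnov class. Its boundary function $h\ell_z$ is integrable, so it belongs to $H^1$. Therefore $(Xh)(z)=\int h\ell_z\,\zeta\,dm=0$.
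\end{proof}

On $H^2$, the central step of \cite{Bo} is a special case of the theorem. If $W\colon h\mapsto\psi\cdot(h\circ\phi)$ is invertible, then $W^{-1}T_\phi=T_zW^{-1}$. So $\phi\circ\sigma$ is inner for some selfmap $\sigma$, and $\phi$ is inner by (F3).

When $X$ extends to $L^2$, the argument can be run in both variables. Let $M_f$ denote multiplication by $f$ on $L^2$.

\begin{theorem}\label{lift}
Suppose that $XT_f=T_gX$ and that either
\begin{itemize}
\item[(i)] $X$ extends to an operator $\hat X$ on $L^2$ with $\hat XM_f=M_g\hat X$, or
\item[(ii)] $XT_f^*=T_g^*X$.
\end{itemize}
Then for almost every $z\in\D$, we have $(Xh)(z)=0$ for every $h\in H^2$ that vanishes on $\Sigma_0(z)$.
\end{theorem}

\begin{proof}
That (ii) implies (i) is a standard fact about subnormal operators (cf.\ \cite{Br}), and we recall the proof. Assume that $\|X\|\le1$. By (ii), $X^*X$ commutes with $T_f$, and hence so does $D=(I-X^*X)^{1/2}$. For $h_0,\dots,h_n\in H^2$, expanding the norms and using $\langle\bar f^ja,\bar f^kb\rangle=\langle f^ka,f^jb\rangle$, and likewise for $g$, gives
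\[
\Bigl\|\sum\bar f^jh_j\Bigr\|^2-\Bigl\|\sum\bar g^jXh_j\Bigr\|^2=\Bigl\|\sum\bar f^jDh_j\Bigr\|^2\ge0 .
\]
Thus $\sum\bar f^jh_j\mapsto\sum\bar g^jXh_j$ defines a contraction on a closed subspace that contains $H^2$ and reduces $M_f$. Extending it by zero gives $\hat X$.

Now assume (i), and define $\hat Y$ on $L^2$ by $[\hat Xa,b]=[a,\hat Yb]$. Then $\hat YM_g=M_f\hat Y$. Since $H^2$ is its own annihilator and is invariant under $\hat X$, it is invariant under $\hat Y$. The restriction $Y$ of $\hat Y$ to $H^2$ satisfies $YT_g=T_fY$.

Suppose that $g(z)=f(w)=\lambda$. Both $(f-\lambda)c_w$ and $(g-\lambda)c_z$ belong to $H^2$, and
\[
N_X(z,w)=[(f-\lambda)\ell_z,c_w]=X\bigl((f-\lambda)c_w\bigr)(z).
\]
In the same way, $N_Y(w,z)=Y((g-\lambda)c_z)(w)$. Therefore
\begin{align*}
N_X(z,w)&=[\hat X((f-\lambda)c_w),c_z]=[\hat Xc_w,(g-\lambda)c_z]\\
&=[c_w,Y((g-\lambda)c_z)]=N_Y(w,z).
\end{align*}
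Let $(u,\phi)$ be a branch on which $N_X$ is not identically zero. Step 2 for $X$ shows that $u$ is inner. Step 2 for $Y$, applied to the branch $(\phi,u)$ of the curve with the coordinates exchanged, shows that $\phi$ is inner. Step 3 now applies with $\Sigma_0(z)$ in place of $\Sigma(z)$.
\end{proof}

This classifies analytic Toeplitz operators up to unitary equivalence and multiplicity. Write $T^{(n)}$ for the direct sum of $n$ copies of $T$, where $1\le n\le\infty$.

\begin{corollary}\label{stable}
The operators $T_f^{(\infty)}$ and $T_g^{(\infty)}$ are unitarily equivalent if and only if $g\circ u=f\circ v$ for some inner functions $u$ and $v$. In particular, such $u$ and $v$ exist whenever $T_f$ and $T_g$ are unitarily equivalent.
\end{corollary}

\begin{proof}
A nonzero matrix entry of a unitary equivalence is an intertwiner satisfying (ii). Hence some $\Sigma_0(z)$ is nonempty. Conversely, \eqref{wold} shows that $T_{g\circ u}$ is unitarily equivalent to $T_g^{(\deg u)}$, and $T_{f\circ v}$ to $T_f^{(\deg v)}$.
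\end{proof}

\section{Applications}

Theorem~\ref{main} determines the extended eigenvalues studied in \cite{BS}: for $\lambda\ne0$, the equation $T_fX=\lambda XT_f$ has a nonzero solution exactly when $f\circ u=\lambda\,f\circ\phi$ for some inner $u$ and some selfmap $\phi$. It also tells us when one commutant is contained in another. For the rest of the paper, pairs and the sets $\Sigma(z)$ and $\Sigma_0(z)$ refer to $(f,f)$.

\begin{corollary}\label{comm}
For $k\in H^\infty$, we have $\{T_f\}'\subseteq\{T_k\}'$ if and only if $k\circ u=k\circ\phi$ for every pair $(u,\phi)$. The operators $T_k$ with this property make up the double commutant of $T_f$. In particular, $\{T_f\}'=\{T_z\}'$ if and only if $u=\phi$ for every pair.
\end{corollary}

\begin{proof}
If the condition holds, then $(k-k(z))h$ vanishes on $\Sigma(z)$ for all $z$ and all $h\in H^2$. By Theorem~\ref{main}(b), each $X\in\{T_f\}'$ then satisfies $X(kh)=kXh$. Conversely, suppose that $\{T_f\}'\subseteq\{T_k\}'$ and let $(u,\phi)$ be a pair. The operators $X_j=W_j^*C_\phi$ commute with $T_k$, so \eqref{wold} gives
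\[
0=X_jT_k1-T_kX_j1=W_j^*(k\circ\phi-k\circ u)
\]
for every $j$. Hence $k\circ\phi=k\circ u$. Finally, every operator in the double commutant commutes with $T_z$, and is therefore of the form $T_k$.
\end{proof}

Next we take up reducing subspaces. For a group $\Gamma$ of automorphisms of $\D$, let $H^\infty(\Gamma)$ be the algebra of all $k\in H^\infty$ with $k\circ\gamma=k$ for every $\gamma\in\Gamma$. The idea of factoring $f$ through a Riemann surface is due to Cowen \cite{C1}, and Stephenson \cite{S2} developed it for solutions of $f\circ u=f\circ v$. We give the construction we need in full. Theorem~\ref{lift} is what shows that it accounts for all reducing subspaces.

\begin{theorem}\label{red}
Let $f\in H^\infty$ be nonconstant. There are an inner function $\theta$, a discrete group $\Gamma$ of automorphisms acting freely on $\D$, and $F\in H^\infty(\Gamma)$ such that $f=F\circ\theta$ and the reducing subspaces of $T_f$ are exactly the subspaces that reduce $T_{k\circ\theta}$ for every $k\in H^\infty(\Gamma)$.

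Consequently, $T_f$ has a nontrivial reducing subspace if and only if at least one of the following holds:
\begin{itemize}
\item[(i)] $f=k\circ u$ for some $k\in H^\infty$ and some inner $u$ of degree greater than one;
\item[(ii)] $f\circ\gamma=f$ for some automorphism $\gamma$ of $\D$ other than the identity.
\end{itemize}
\end{theorem}

\begin{proof}
We start with an observation.
\begin{itemize}
\item[$(*)$] If $v_1,v_2$ are inner and $v_1(t_1)=v_2(t_2)$, then there are inner functions $a_1,a_2$ with $v_1\circ a_1=v_2\circ a_2$ and $a_i(0)=t_i$.
\end{itemize}
Indeed, take a branch $(a_1,a_2)$ of the curve $v_1(z)=v_2(w)$ that sends $0$ to $(t_1,t_2)$. By (F1), each set $\{|a_i^*|=1\}$ agrees up to a null set with $\{|(v_i\circ a_i)^*|=1\}$, and the latter does not depend on $i$. By (B3), both sets have full measure.

Write $z\sim w$ if $w\in\Sigma_0(z)$. This relation is reflexive and symmetric. It is also transitive: if $(u_1,v_1)$ and $(v_2,u_2)$ are inner pairs and $v_1(t_1)=v_2(t_2)$, then $(*)$ produces the inner pair $(u_1\circ a_1,u_2\circ a_2)$, so $u_1(t_1)\sim u_2(t_2)$. By (B2) and (F3), the graph of $\sim$ is the union of the images of those branches of $V=\{f(z)=f(w)\}$ whose coordinates are both inner. By (B1), it is a closed union of irreducible components of $V$.

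Let $R=\D/{\sim}$, with quotient map $\pi$. The saturation of an open set $U$ is the union of the open sets $u(v^{-1}(U))$ over all inner pairs $(u,v)$. So $\pi$ is open, and since the graph is closed, $R$ is Hausdorff. The function $f$ descends to a continuous function $f_0$ on $R$.

To make $R$ a Riemann surface, fix $a\in\D$. Choose a coordinate $s$ mapping a neighborhood $U$ of $a$ onto a disk centered at $s(a)=0$, such that $f=f(a)+s^n$. Then $V\cap(U\times U)$ is the union of the disks $s(w)=\epsilon s(z)$ with $\epsilon^n=1$. Each disk lies in one irreducible component of $V$ and meets no other component except possibly at $(a,a)$. So the graph of $\sim$ in $U\times U$ is a union of some of these disks. The corresponding numbers $\epsilon$ form a group, whose order $q$ divides $n$. Thus $s^q$ induces a homeomorphism $x$ of $\pi(U)$ onto a disk, and $f_0=f(a)+x^{n/q}$ there. Since $f_0$ is a local coordinate away from the centers of these charts, the transition maps are analytic away from the centers. By continuity they are analytic everywhere.

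Now $R$ is a connected Riemann surface on which $f_0$ is bounded, analytic and nonconstant. It therefore has a universal covering map $p\colon\D\to R$. Let $\Gamma$ be the deck group, lift $\pi$ to a selfmap $\theta$ with $\pi=p\circ\theta$, and put $F=f_0\circ p$. Then $F\in H^\infty(\Gamma)$ and $f=F\circ\theta$.

We claim that $\theta$ is inner. Since $f$ is nonconstant, there is a Borel set $A\subset\C$ with $0<m(\{f^*\in A\})<1$. The function $\mu=P[1_A\circ f^*]$ takes values in $(0,1)$, and almost all of its radial limits are $0$ or $1$. By (F1) and (F2), $\mu\circ u=\mu\circ v$ for every inner pair $(u,v)$. Hence $\mu=\mu_0\circ p\circ\theta$ for a continuous function $\mu_0\colon R\to(0,1)$. At any $\xi$ with $|\theta^*(\xi)|<1$, the radial limit of $\mu$ is $\mu_0(p(\theta^*(\xi)))\in(0,1)$. Such points therefore form a null set, as claimed.

Let $X$ be the orthogonal projection onto a reducing subspace of $T_f$, and let $k\in H^\infty(\Gamma)$. The function $k\circ\theta$ factors through $\pi$, so $(k\circ\theta-k(\theta(z)))h$ vanishes on $\Sigma_0(z)$ for each $h\in H^2$. By Theorem~\ref{lift}, $X$ commutes with $T_{k\circ\theta}$. The converse is the case $k=F$. This proves the first assertion.

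Suppose that (i) and (ii) both fail. Then $\theta$ is an automorphism. Since $f$ is invariant under $\theta^{-1}\Gamma\theta$, the group $\Gamma$ is trivial. Taking $k=\theta^{-1}$, we see that every reducing subspace of $T_f$ reduces $T_z$, which is irreducible. In the other direction, (i) makes $T_f$ reducible by \eqref{wold}. If (ii) holds, then $h\mapsto\sqrt{\gamma'}\cdot(h\circ\gamma)$ is a nonscalar unitary operator commuting with $T_f$, and its spectral projections reduce $T_f$.
\end{proof}

We do not compute the lattice of reducing subspaces for a general group $\Gamma$; for special groups see \cite{Ab,AB}. When $T_f$ is irreducible, Corollary~\ref{stable} can be made exact. The following result may be compared with those of Cowen \cite{C3}, which assume finite valence at some point.

\begin{corollary}
Suppose that $T_f$ is irreducible and $1\le n\le\infty$. Then $T_g$ is unitarily equivalent to $T_f^{(n)}$ if and only if $g=f\circ\sigma$ for an inner function $\sigma$ of degree $n$.
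\end{corollary}

\begin{proof}
Sufficiency is \eqref{wold}. For necessity, Corollary~\ref{stable} gives inner functions $u,v$ with $g\circ u=f\circ v$. Since $T_f$ is irreducible, $\theta$ is an automorphism and $\Gamma$ is trivial, so $\sim$ is equality. If $u(t_1)=u(t_2)$, apply $(*)$ with $v_1=v_2=u$. Then $(v\circ a_1,v\circ a_2)$ is an inner pair, and hence $v(t_1)=v(t_2)$. Thus $v=\sigma\circ u$ for an analytic $\sigma\colon u(\D)\to\D$. The relatively closed set $\D\setminus u(\D)$ has capacity zero, so $\sigma$ extends to a selfmap of $\D$. It is inner by (F3), and $g=f\circ\sigma$. Finally, $T_f^{(\deg\sigma)}$ and $T_f^{(n)}$ are unitarily equivalent, so irreducibility gives $\deg\sigma=n$.
\end{proof}

Our last result shows that the counterexamples of \cite{Ab,C2} to the question of Deddens and Wong have no continuous counterparts. Put
\[
G(z)=P[|f^*|^2](z)-|f(z)|^2\quad(z\in\D),
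\]
and let $G=0$ on $\partial\D$. Since $f$ is nonconstant, $G>0$ on $\D$. Recall that $f\in\mathrm{VMOA}$ precisely when $G(z)\to0$ as $|z|\to1$. This clearly holds if $f$ is continuous on the closed disk.

\begin{theorem}\label{disk}
Let $f$ be a nonconstant function in the disk algebra or, more generally, in $H^\infty\cap\mathrm{VMOA}$. Then $f=F\circ B$ for some $F\in H^\infty$ and some finite Blaschke product $B$ such that $\{T_f\}'=\{T_B\}'$.
\end{theorem}

\begin{proof}
Let $(u,\phi)$ be a pair. The bounded harmonic function $P[|f^*|^2]$ is the real part of a function in $H^2$. By (F1), the radial limits of $P[|f^*|^2]\circ\phi$ are therefore $|(f\circ\phi)^*|^2+G\circ\phi^*$ a.e., and those of $P[|f^*|^2]\circ u$ are $|(f\circ u)^*|^2$ a.e. Since $f\circ u=f\circ\phi$, subtraction gives
\begin{equation}\label{garsia}
G\circ\phi-G\circ u=P[G\circ\phi^*].
\end{equation}

We first show that $\phi$ is inner. If it is not, then $G\circ\phi>G\circ u$ everywhere on $\D$, by \eqref{garsia}. The set $f(\D\setminus u(\D))$ has area zero, so there is a $\lambda\in f(\D)$ with $f^{-1}(\lambda)\subseteq u(\D)$. Take $z_0\in f^{-1}(\lambda)$. Given $z_n\in f^{-1}(\lambda)$, choose $t_n$ with $u(t_n)=z_n$ and put $z_{n+1}=\phi(t_n)$. Then $f(z_{n+1})=\lambda$ and $G(z_{n+1})>G(z_n)$. The points $z_n$ are thus distinct zeros of $f-\lambda$, so $|z_n|\to1$ and $G(z_n)\to0$. This contradicts $G(z_n)\ge G(z_0)>0$. Hence every pair is an inner pair.

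Now take $\pi=p\circ\theta$, $\Gamma$ and $F$ from the proof of Theorem~\ref{red}. By \eqref{garsia}, $G$ is constant on each fiber of $\pi$. Each fiber therefore lies in a compact subset of $\D$, as well as in a level set of $f$, and so is finite. By (F4) and the countability of $\Gamma$, there is an $a\in\D$ such that $(\theta-b)/(1-\bar b\theta)$ is a Blaschke product for every $b$ in the orbit of $a$. The finite set $\pi^{-1}(p(a))$ is the disjoint union of the nonempty sets $\theta^{-1}(\gamma(a))$, $\gamma\in\Gamma$. It follows that $\theta$ is a finite Blaschke product and that $\Gamma$ is finite. An automorphism of finite order has a fixed point in $\D$, so $\Gamma$ is trivial and $p$ is injective.

Put $B=\theta$. Every pair $(u,\phi)$ is inner and so satisfies $B\circ u=B\circ\phi$. By Corollary~\ref{comm}, $\{T_f\}'\subseteq\{T_B\}'$. The opposite inclusion holds because $T_f=F(T_B)$ is a weak operator limit of polynomials in $T_B$.
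\end{proof}

\end{document}
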